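# Hyperbolic towers and irrational stable commutator length in the theory of free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use hyperbolic towers to show that Calegari's rationality theorem for stable commutator length does not extend from free groups to limit groups. We construct a one-relator group, elementarily equivalent to a free group, which contains an element of stable commutator length $27312+24\sqrt{110}$. Every real quadratic field is generated by a value obtained in this way. We also give a finitely generated model of the theory of free groups with an integral second homology class of irrational Gromov norm.

## 1 Introduction

Let $G$ be a group and $g\in[G,G]$. The commutator length $\mathrm{cl}(g)$ is the least number of commutators whose product is $g$, and the stable commutator length is $\mathrm{scl}(g)=\lim \mathrm{cl}(g^n)/n$. Our starting point is the following result of Calegari.

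**Theorem 1.1** [3]**:** *In a free group, stable commutator length takes only rational values.*

Zhuang [18] showed that this fails for some finitely presented groups of homeomorphisms of the line. Calegari asked to which wider classes his theorem extends, for instance among hyperbolic groups or groups acting nicely on trees (see the introduction of [7]).

Rationality holds in free products of abelian groups [5], which include the simplest non free limit groups. Chen extended it to free products of groups on which scl vanishes [6], and to graphs of groups with cyclic vertex and edge groups [7]. It also holds for non filling curves in closed surfaces (see [8]). For graphs of free groups with cyclic edge groups, Calegari proved the analogous statement that the unit ball of the Gromov norm on $H_2$ is a rational polyhedron [2].

Among limit groups, the closest to free groups are the finitely generated models of the theory $T_{fg}$ of non abelian free groups. The condition $\mathrm{cl}(x^n)\le m$ is first order, so $\mathrm{scl}(g)$ depends only on the type of $g$. In such a model, any finite part of the sequence $\mathrm{cl}(g^n)$ therefore also occurs in a free group. This singles out the following case of Calegari's question.

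**Question 1:** *Is stable commutator length rational in limit groups? Is it at least rational in the finitely generated models of $T_{fg}$?*

We know of no earlier irrational value in a limit group. We answer both parts in the negative.

**Theorem 1.2:** *Let $p\ge 24$ be a multiple of $4$. There is a one-relator group $G_p$, which is a hyperbolic floor over a non abelian free group, and an element $w\in[G_p,G_p]$ such that*
$$\mathrm{scl}(w)=2p^3-\frac{p(p+4)}2+\frac p2\sqrt{(p-2)(p-4)}.$$

This number is irrational, since $(p-2)(p-4)=(p-3)^2-1$. The group $G_p$ is a model of $T_{fg}$, a hyperbolic limit group, and a graph of free groups with cyclic edge groups.

The construction is a hyperbolic floor resembling those studied by Louder, Perin and Sklinos [14, Sections 3.4 and 5]. They obtain unexpected tower structures by gluing several boundary components of a surface to the same circle, and by adding a free factor. In their four-holed sphere floor, the boundary components are glued along inverse pairs of elements. We glue them along powers of one element, with exponents of both signs whose sum is *not* zero. The two signs allow copies of the surface to fill a hyperbolic plane. The non zero sum allows the area of a disc in this plane to be read from the letters on its boundary. With free factors added, scl then computes the isoperimetric constant of a hyperbolic tiling.

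Section 2 recalls what we need about scl. In Section 3 we define hyperbolic towers and build our floor. Section 4 compares length and area in this floor, and Section 5 proves Theorem 1.2. Section 6 gives applications to elementary extensions and to the Gromov norm.

## 2 Stable commutator length

The facts in this section can be found in [4, Chapters 2 and 4]. All surfaces are compact and oriented. We write $\chi^-(\Sigma)$ for the Euler characteristic of $\Sigma$ after its disc and sphere components are deleted. Compressing $\Sigma$ along a simple closed curve does not increase $-\chi^-$.

Let $g$ be a null-homologous loop in a space $X$. A map $\Sigma\to X$ is *admissible of degree $n$* if the boundary components of $\Sigma$ read powers of $g$ whose exponents sum to $n$. Then
$$\mathrm{scl}(g)=\inf\frac{-\chi^-(\Sigma)}{2|n|},\tag{1}$$
where the infimum is over admissible maps of non zero degree.

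Homomorphisms do not increase scl, so the inclusion of a retract preserves it. The boundary of a surface of genus $m\geq 1$ with one boundary component has scl equal to $m-\frac12$ in the fundamental group of that surface. In particular, an admissible surface of degree $n$ for the boundary of a punctured torus satisfies $-\chi^-\ge |n|$.

A function $\psi:G\to\mathbb R$ is a *quasimorphism of defect at most $D$* if $|\psi(gg')-\psi(g)-\psi(g')|\le D$ for all $g,g'$. Its *homogenization* $\varphi(g)=\lim\psi(g^n)/n$ has defect at most $4D$, is invariant under conjugation, and satisfies $\varphi(g^n)=n\varphi(g)$ for $n\in\mathbb Z$. For a surface $Y$ mapping to a space with fundamental group $G$, let $\varphi(\partial Y)$ be the sum of the values of $\varphi$ on its boundary components.

**Lemma 2.1:** *Let $\varphi$ be a homogeneous quasimorphism of defect at most $D$. If $Y$ is connected and $\chi(Y)\le0$, then $|\varphi(\partial Y)|\le -D\chi(Y)$.*

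*Proof.* For an annulus or a torus both sides vanish. Otherwise cut $Y$ into $-\chi(Y)$ pairs of pants. Each contributes at most $D$ in absolute value, and the values on the cutting curves cancel. ∎

## 3 Hyperbolic towers

### 3.1 Floors and towers

We need only the simplest kind of floor; see [14] and [9] for the general notion.

**Definition 3.1:** *Let $H=\pi_1(X_H)$ be a non abelian torsion-free hyperbolic group. Let $Q$ be a connected surface with non empty boundary, which is a punctured torus or satisfies $\chi(Q)\le-2$. Glue each component of $\partial Q$ to an essential loop of $X_H$, and let $G$ be the fundamental group of the result. We call $G$ a hyperbolic floor over $H$ if there is a retraction $G\to H$ under which $\pi_1(Q)$ has non abelian image.*

*A hyperbolic tower over $H$ is a group obtained from $H$ by finitely many floors and free products with $\mathbb Z$.*

Such a tower is again torsion-free hyperbolic, by the combination theorem of Bestvina and Feighn. The following result comes from the solution of Tarski's problem by Sela [16, 17] and by Kharlampovich and Myasnikov [13]. It is stated in this form in [9, Theorem 2.1].

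**Theorem 3.2:** *If $G$ is a hyperbolic tower over $H$ in the sense of Definition 3.1, then $H$ is an elementary subgroup of $G$.*

In particular, a tower over a non abelian free group is a model of $T_{fg}$, and hence a limit group. Our computation of scl does not depend on Theorem 3.2.

### 3.2 An unbalanced floor

Fix $p=4k$ with $k\ge6$. Put $B(x,y,c)=x\,c\,y\,c\,x^{-1}c\,y^{-1}c$, and consider the cyclic word
$$r=B(x_1,x_2,c)\cdot x_3\,c^{-1}B(x_4,x_5,c^{-1})\,x_3^{-1}c\cdot x_6\,c\,x_6^{-1}c\cdot\prod_{j=7}^k x_j\,c^{-1}x_j^{-1}c .$$
It has length $p$, and alternates between letters $x_j^{\pm1}$ and letters $c^{\pm1}$. It has the following properties.

* **(R1)** Each of $x_j$ and $x_j^{-1}$ occurs exactly once. For suitable signs $\varepsilon_j,\varepsilon'_j$, they occur in the subwords $c^{\varepsilon_j}x_jc^{\varepsilon'_j}$ and $c^{\varepsilon'_j}x_j^{-1}c^{\varepsilon_j}$.
* **(R2)** Both $c$ and $c^{-1}$ occur, and the exponent sum of $c$ is $2$.

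Let $P=\langle c,x_1,\dots,x_k\mid r\rangle$, with presentation complex $X_P$. Let $X_M$ be obtained by gluing the boundary of a punctured torus $T$ to the loop $c$. Its fundamental group $M$ is the one-relator group on $a,b,x_1,\dots,x_k$ whose relator is $r$ with $[a,b]$ substituted for $c$.

**Lemma 3.3:** *For every finitely generated free group $F$, the group $M*F$ is a hyperbolic floor over the free group $\langle a,b\rangle*F$. Moreover $c$ has infinite order, and $P$ embeds in $M$.*

*Proof.* Take a $p$-gon reading $r$, and glue the side $x_j$ to the side $x_j^{-1}$ for each $j$. This gives an orientable surface $Q$ with $\chi(Q)=1-k$. The complex $X_P$ is obtained by gluing $\partial Q$ to the circle $c$.

Along $\partial Q$, the side preceding $x_j^{\pm1}$ is followed by the side which comes after $x_j^{\mp1}$. Tracing the sides, we find $k-3$ boundary components, which read
$$c^{k},\quad c^{-5},\quad c,\quad\text{and } k-6 \text{ times } c^{-1}.$$
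Hence $Q$ has genus $2$. Both $X_P$ and $X_M$ are thus graphs of spaces with $\pi_1$-injective edge maps, which gives the second assertion.

Write
$$\pi_1(Q)=\langle \alpha_1,\beta_1,\alpha_2,\beta_2,\gamma_1,\dots,\gamma_{k-3}\mid[\alpha_1,\beta_1][\alpha_2,\beta_2]=\gamma_1\cdots\gamma_{k-3}\rangle.$$
Send $\alpha_i$ to $a$, $\beta_i$ to $b$, and each $\gamma_i$ to the power of $c=[a,b]$ which it reads. The exponents sum to $2$, so this defines a homomorphism onto $\pi_1(T)$. It is realized by a map $Q\to T$ which agrees with the gluing map on $\partial Q$. This gives a retraction $M\to\langle a,b\rangle$, which we extend by the identity on $F$. ∎

## 4 Length and area

Tile the hyperbolic plane by regular right-angled $p$-gons. The edges lie on complete geodesics, which we call *lines*. Colour the sides of one tile alternately red and blue, and propagate the colouring by reflections. Each vertex then lies on one red line and one blue line.

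We measure area in units of $\pi/2$. A tile has area $p-4$, and a geodesic triangle has area at most $2$. Put
$$h=\sqrt{\frac{p-2}{p-4}},\qquad d=\frac{p-4}{2}.$$
Then $d$ is an integer, $d\ge10$, and $(h+1)d\le p$.

### 4.1 The tiling

We use the following result of Häggström, Jonasson and Lyons [10, Theorem 4.1], also proved by Higuchi and Shirai [12]. It is their formula for the edge isoperimetric constant of the planar graph with vertex degree $p$ and face degree $4$, which is dual to our tiling.

**Theorem 4.1:** *A union of $t$ tiles has at least $\sqrt{(p-2)(p-4)}\;t=h(p-4)t$ boundary edges.*

**Lemma 4.2:** *Suppose a closed edge path in the tiling has length $E$, changes colour $C$ times (cyclically), and encloses signed area $A$. Then $E\ge hA$ and $C\ge A$. If $C=A$, then $C=0$.*

*Proof.* For $i\ge1$, let $K_i$ be the union of the tiles around which the winding number is at least $i$. The areas of the $K_i$ sum to at least $A$. Their boundary lengths sum to at most $E$, since the jump of the winding number across an edge is at most the number of times this edge is traversed. Theorem 4.1 gives $E\ge hA$.

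Now remove all backtracking. This preserves $A$ and does not increase the number of colour changes. If nothing is left, then $A=0$ and we are done. Otherwise we obtain a closed polygon with $C'$ right angles, where $0<C'\le C$. Cone it to a point lying on no line. At each vertex of the polygon, the two base angles of the adjacent triangles sum to at least $\pi/2$. The angles at the cone point are positive. So the total unsigned area of the $C'$ triangles is strictly less than $C'$, and $A<C$. ∎

Let $K$ be a convex union of tiles, and let $K'$ be the union of all tiles which meet $K$. A *corner* of $K$ is a vertex belonging to exactly one of its tiles.

**Lemma 4.3:** *The set $K'$ is convex. Suppose a component of $\partial K$ is closed and has $E$ edges and $C$ corners. Then the corresponding numbers $E',C'$ for $K'$ satisfy*
$$E'-hC'=\lambda(E-hC),\qquad\text{where }\ \lambda=p-3-\sqrt{(p-3)^2-1}\in(0,1).$$
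*The same holds, counting per period, for a component invariant under a translation which preserves $K$ and the tiling.*

*Proof.* From each vertex of $\partial K$, draw the outward rays perpendicular to the adjacent boundary edges. These rays lie on lines. By convexity they cut the complement of $K$ into a half-strip for each boundary edge and a quadrant for each corner. Each of these regions contains exactly one tile meeting $K$.

The new tiles in two adjacent regions share the first edge of a ray, and $\partial K'$ is straight at the far end of this edge. All other vertices of $\partial K'$ are corners. So $K'$ is locally convex and connected, hence convex.

The tile in a half-strip contributes $p-3$ edges and $p-4$ corners to $\partial K'$. The tile in a quadrant contributes $p-2$ edges and $p-3$ corners. Therefore
$$E'=(p-3)E+(p-2)C,\qquad C'=(p-4)E+(p-3)C,$$
and the formula follows. ∎

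### 4.2 Developing words

A *frame* is a vertex of the tiling together with a direction along its red line. Let $\Gamma$ be the group of orientation preserving isometries of the coloured tiling. It is a cocompact Fuchsian group, and it acts simply transitively on frames. Call the left side of a frame its side $+$, and the right side its side $-$.

Each letter moves a frame along one edge, as follows.

* The letter $c$ moves it forward along its red line.
* The letter $x_j$ moves it along the blue edge on its side $\varepsilon_j$. The new frame is the one which has this edge on its side $\varepsilon'_j$.

Inverse letters perform the inverse moves. Starting from a fixed frame, a word $u$ thus *develops* into an edge path. The moves commute with $\Gamma$. So the final frame is the image of the initial one under an element $\rho(u)\in\Gamma$, and $\rho$ is a homomorphism.

By (R1), the word $r$ develops counterclockwise around a tile and returns to its initial frame. Indeed, along each letter $c^\varepsilon$ this tile lies on side $\varepsilon$ of the frame. Hence $\rho$ is defined on $P$.

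Close the development of $u$ by a geodesic segment, and let $A(u)$ be the signed area enclosed. Let $\eta(u)$ be $d$ times the exponent sum of $c$ in $u$. By (R2), inserting $r^{\pm1}$ in a word changes both $A$ and $\eta$ by $\pm(p-4)$. Thus
$$\psi=A-\eta$$
is a well defined function on $P$. In particular, $A(u)=\eta(u)$ whenever $u$ is trivial in $P$.

The difference $A(uu')-A(u)-A(u')$ is the signed area of a geodesic triangle, so $\psi$ has defect at most $2$. This is the usual construction of quasimorphisms from area, as in [1]. The homogenization $\varphi$ of $\psi$ has defect at most $8\le d$, and $\varphi(c)=-d$.

**Proposition 4.4:** *Let $u$ be a word of length $E$ which, read cyclically, passes $C$ times between the alphabets $\{c^{\pm1}\}$ and $\{x_j^{\pm1}\}$. Put $\bar A=\varphi(u)+\eta(u)$. Then $E\ge h\bar A$ and $C\ge\bar A$.*

*Proof.* We have $\bar A=\lim A(u^m)/m$. If $\rho(u)$ has finite order, apply Lemma 4.2 to the powers of $u$ whose development is closed.

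Otherwise $\rho(u)$ is a translation along an axis $L$. Following Scott [15] (see also [11]), let $K_0$ be the intersection of all half-planes which are bounded by lines and contain the $1$-neighbourhood of $L$. This is a $\rho(u)$-invariant convex union of tiles.

The set $K_0$ lies within bounded distance of $L$. To see this, drop the perpendicular from a point $y$ to $L$. A line which meets both this segment and the $1$-neighbourhood of $L$ passes within a uniform distance of the foot of the perpendicular. So there are boundedly many such lines. If $y$ is far from $L$, some other line crosses the segment, and it separates $y$ from the neighbourhood.

Set $K_{j+1}=K_j'$. Consider the component of $\partial K_j$ lying to the left of $L$, and let $E_j,C_j$ be its numbers of edges and corners per period. By the Gauss–Bonnet formula, the area per period between $L$ and this component is $C_j$.

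Follow the development of $u^m$, and return along $m$ periods of this component, using two connecting paths of length bounded independently of $m$. The resulting closed path has length $m(E+E_j)+O(1)$. It has $m(C+C_j)+O(1)$ colour changes, and signed area $m(\bar A+C_j)+O(1)$. Letting $m\to\infty$ in Lemma 4.2 gives
$$E+E_j\ge h(\bar A+C_j),\qquad C+C_j\ge\bar A+C_j .$$
By Lemma 4.3, $E_j-hC_j\to0$ as $j\to\infty$. Both inequalities follow. ∎

The next lemma says that $\varphi$ still controls surfaces after $T$ has been added.

**Lemma 4.5:** *Let $Y$ be a connected surface with non empty boundary which is not a disc. For any map $Y\to X_M$ sending $\partial Y$ into $X_P$, we have $|\varphi(\partial Y)|\le-d\,\chi(Y)$.*

*Proof.* Let $\sigma$ be a circle in the interior of $T$ parallel to $\partial T$. Among the maps transverse to $\sigma$ with the given boundary values, choose one for which the preimage of $\sigma$ has the fewest components.

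No component of this preimage bounds a disc in $Y$. Such a component would have degree zero over $\sigma$, because $c$ has infinite order. We could then remove it by mapping a slightly larger disc into a circle parallel to $\sigma$.

So the preimage cuts $Y$ into surfaces $Y_P$ and $Y_T$, on the two sides of $\sigma$, without disc components. Let $m$ be the total degree of $\partial Y_T$ over $\sigma$. Then $|m|\le-\chi(Y_T)$. Using Lemma 2.1, we get
$$|\varphi(\partial Y)|\le|\varphi(\partial Y_P)|+|m\,\varphi(c)|\le-d\,\chi(Y_P)-d\,\chi(Y_T).\qquad∎$$

Finally, the whole tiling maps to $X_P$.

**Lemma 4.6:** *The edges of the tiling can be oriented and labelled, the red ones by $c$ and the blue ones by the $x_j$, so that every tile reads the cyclic word $r$ counterclockwise.*

*Proof.* The red lines are disjoint. They cut the plane into regions whose adjacency graph is a tree. Within one region, the tiles form a tree under adjacency across blue edges.

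By (R1), a labelling of one tile extends uniquely to its region. Again by (R1), consecutive edges of a red line bounding this region are read with the same sign. So each such line is oriented consistently.

To cross a red line, label one tile on the other side so that it reads the common edge with the opposite sign. This is possible by (R2). The extension to the new region then agrees with the old labelling along the entire line. ∎

## 5 An irrational value

We now encode the isoperimetric problem in a single element. The description of surfaces in a free product by closed paths in a finite graph follows Calegari [5] and Chen [6].

### 5.1 A weighted graph

Let $\Delta_0$ be the directed graph with a red vertex and a blue vertex, and the following edges:

* two loops at the red vertex, labelled $c$ and $c^{-1}$;
* $2k$ loops at the blue vertex, labelled $x_j^{\pm1}$;
* one edge in each direction between the two vertices, with empty label. We call these two edges *switches*.

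For a path $\gamma$, let $E(\gamma)$ be its number of letters and $C(\gamma)$ its number of switches. We apply $\eta$ and $\varphi$ to a path through its label.

Let $\Delta$ be the cover of $\Delta_0$ with vertex set $V(\Delta_0)\times(\mathbb Z/p)^2$, in which the lifts of an edge $e$ add $(E(e),\,C(e)-\eta(e))$ to the second coordinate. Thus every closed path $\gamma$ of $\Delta$ satisfies
$$E(\gamma)\equiv0,\qquad C(\gamma)-\eta(\gamma)\equiv0\pmod p.\tag{2}$$
Closed paths are always directed and non empty. A closed path is *null* if its label is trivial in $P$, or equivalently in $M$. Define the *weight* of a path by
$$W(\gamma)=\frac1p\Big(\big(E(\gamma)-h\,\eta(\gamma)\big)+\big(C(\gamma)-\eta(\gamma)\big)\Big).$$
It is the sum of the weights of the edges of $\gamma$.

**Lemma 5.1:** *Let $Y\to X_M$ be a connected surface with non empty boundary, whose boundary components read the labels of closed paths $\gamma_1,\dots,\gamma_l$ of $\Delta$. Then $\chi(Y)\le\sum_i W(\gamma_i)$.*

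*Proof.* Note that the label of a closed path changes alphabet at most as often as the path crosses a switch.

Suppose first that $Y$ is a disc. Then $\gamma_1$ is null, so its development is closed and has signed area $\eta(\gamma_1)$. By Lemma 4.2, both $E-h\eta$ and $C-\eta$ are non negative on $\gamma_1$. If $C-\eta>0$, then $C-\eta\ge p$ by (2), so $W\ge1$. If $C-\eta=0$, then $C=\eta=0$ by Lemma 4.2. In this case $E>0$, so $E\ge p$ by (2), and again $W\ge1$.

Suppose now that $Y$ is not a disc. Proposition 4.4 gives $pW(\gamma_i)\ge(h+1)\varphi(\gamma_i)$. By Lemma 4.5,
$$\sum_iW(\gamma_i)\ \ge\ \frac{(h+1)d}{p}\,\chi(Y)\ \ge\ \chi(Y),$$
since $(h+1)d\le p$ and $\chi(Y)\le0$. ∎

Consider the closed path of $\Delta_0$ which reads $r$ and has $p$ switches. Let $v_0(e)$ be the number of times it crosses the edge $e$, and let $v$ be the pullback of $v_0$ to the edges of $\Delta$. Then
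$$|v|:=\sum_e v(e)=2p^3,\qquad W(v):=\sum_e v(e)W(e)=p\big(2p-(h+1)(p-4)\big).\tag{3}$$
A finite family of closed paths of $\Delta$ has *degree $t$* if it crosses each edge $e$ exactly $t\,v(e)$ times. The next lemma shows that Lemma 5.1 is asymptotically sharp.

**Lemma 5.2:** *There are families of $\nu_j$ null closed paths of $\Delta$, of degrees $t_j$, such that $\liminf\nu_j/t_j\ge W(v)$.*

*Proof.* Let $D_0$ be a tile, and let $D_{j+1}=D_j'$. Suppose $D_j$ has $t_j$ tiles, $E_j$ boundary edges and $C_j$ corners. The Gauss–Bonnet formula gives $C_j=(p-4)t_j+4$, and Lemma 4.3 gives $E_j-hC_j\to0$. Hence
$$\frac{E_j+C_j}{t_j}\longrightarrow(h+1)(p-4).\tag{4}$$

Label the tiling as in Lemma 4.6. Then $\partial D_j$ defines a null closed path $\delta_j$ of $\Delta_0$, with one switch at each corner.

The boundaries of the individual tiles of $D_j$ together cross each edge $e$ of $\Delta_0$ exactly $t_jv_0(e)$ times. Subtract from this the crossings of $\delta_j$. What remains is a pair of inverse letters for each interior edge of $D_j$, and equally many switches in the two directions. We arrange these into $(2pt_j-E_j-C_j)/2$ null closed paths of length two.

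Take the full preimage in $\Delta$ of $\delta_j$ and of these short paths. This is a family of null closed paths of degree $t_j$. A short path adds $(2,0)$ or $(0,2)$ to the coordinate in $(\mathbb Z/p)^2$. These elements have order $p/2$, so the preimage of a short path consists of $2p$ closed paths. Therefore $\nu_j\ge p\,(2pt_j-E_j-C_j)$, and we conclude by (3) and (4). ∎

### 5.2 Proof of Theorem 1.2

Let $U$ be another punctured torus, with boundary loop $z$. For each of the $2p^2$ vertices $q$ of $\Delta$, attach an edge $s_q$ going from the base point of $z$ to the vertex of $X_P\subset X_M$. Call the resulting space $X$. Its fundamental group is
$$G_p=M*\mathbb F_{2p^2+1}.$$
This is a one-relator group, and by Lemma 3.3 it is a hyperbolic floor over a non abelian free group.

For an edge $e$ of $\Delta$ from $q$ to $q'$ with label $g_e$, put $w_e=z\,s_q\,g_e\,s_{q'}^{-1}$. Define
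$$w=\prod_e w_e^{\,v(e)},$$
the product being taken in any fixed order.

The loops $c$ and $z$ are commutators, and each $x_j$ and each $s_q$ has exponent sum zero in $w$. So $w\in[G_p,G_p]$. Every edge of $\Delta$ has distinct endpoints, so $w$ is cyclically reduced in the graph of spaces with vertex spaces $U$ and $X_M$. In particular it has infinite order.

By (3), the theorem follows from the equality
$$\mathrm{scl}(w)=|v|-\tfrac12W(v).$$

**The lower bound.** Take a surface of genus $\mathrm{cl}(w^n)$ mapping to $X$, whose single boundary component reads $w^n$. Make it transverse to the midpoints of the edges $s_q$. Compress along the circles in their preimage, and discard closed components. We obtain a surface $\Sigma$ with $-\chi(\Sigma)\le2\,\mathrm{cl}(w^n)-1$, in which the preimage of the midpoints consists of $n|v|$ arcs.

These arcs cut $\Sigma$ into a surface $Y$ on the side of $X_M$ and a surface $Z$ on the side of $U$. Neither has a closed component, and
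$$-\chi(\Sigma)=n|v|-\chi(Y)-\chi(Z).$$

The boundary components of $Z$ read positive powers of $z$, of total degree $n|v|$. So $Z$ has no disc component, and $-\chi(Z)\ge n|v|$.

Each cutting arc joins an occurrence of some $s_q^{-1}$ to an occurrence of $s_q$. So along $\partial Y$, the label of an edge ending at $q$ is followed by the label of an edge starting at $q$. The components of $\partial Y$ therefore read a family of closed paths of $\Delta$ of degree $n$. Lemma 5.1 gives $\chi(Y)\le nW(v)$.

Altogether $2\,\mathrm{cl}(w^n)-1\ge n\big(2|v|-W(v)\big)$, and the lower bound follows.

**The upper bound.** Take a family of $\nu$ null closed paths of degree $t$. Take also $t$ annuli, each mapped to $X$ by projecting to its core and reading $w$. On each annulus we keep one boundary circle and attach bands to the other.

For each edge $e$, match the $t\,v(e)$ crossings of $e$ by the family with the $t\,v(e)$ factors $w_e$ on the annuli. Whenever $e'$ follows $e$ at a vertex $q$ in a path of the family, attach an untwisted band. It joins the final $s_q^{-1}$ of the corresponding factor $w_e$ to the letter $s_q$ of the corresponding factor $w_{e'}$, and it maps onto the edge $s_q$.

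The resulting surface has Euler characteristic $-t|v|$. Apart from $t$ copies of $w$, its boundary components are of two kinds, described up to a common reversal of orientation.

* There are $\nu$ components reading the labels of the null paths. We cap them with discs.
* The others read positive powers of $z$, of total degree $t|v|$.

Now take two copies of this surface, so that the components reading $z^m$ come in pairs. A product of two disjoint $m$-cycles is a commutator in the symmetric group on $2m$ letters. Hence $U$ has a $2m$-sheeted cover with two boundary components of degree $m$. We cap each pair with such a cover.

We obtain an admissible surface for $w$ of degree $2t$, with $-\chi=4t|v|-2\nu$. Each of its components has a boundary circle reading $w$, so none is a disc or a sphere. By (1),
$$\mathrm{scl}(w)\le|v|-\frac{\nu}{2t}.$$
Applying this to the families of Lemma 5.2 gives the upper bound. ∎

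For $p=24$ we get $\mathrm{scl}(w)=27312+24\sqrt{110}$.

**Remark 5.3:** *Since $\mathrm{scl}(w)$ is irrational, no admissible surface attains the infimum in (1). In a free group the infimum is always attained [3].*

## 6 Elementary extensions and the Gromov norm

We first record which fields occur in Theorem 1.2.

**Corollary 6.1:** *Every real quadratic field is generated by the stable commutator length of an element of a finitely generated model of $T_{fg}$.*

*Proof.* Let $D>1$ be squarefree. Taking a suitable power of a non trivial solution of Pell's equation, we find $x^2-Dy^2=1$ with $x\ge21$, $y>0$ and $x\equiv1\pmod4$. For $p=x+3$ we have $\sqrt{(p-2)(p-4)}=y\sqrt D$. ∎

The failure of rationality is not special to the theory of free groups.

**Corollary 6.2:** *Every non abelian torsion-free hyperbolic group $H$ has a finitely generated elementary extension in which scl takes an irrational value.*

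*Proof.* The retraction of Lemma 3.3, extended by the identity on $H$, makes $H*G_p$ a hyperbolic floor over the free product of $H$ with a free group. So $H*G_p$ is an elementary extension of $H$ by Theorem 3.2. It retracts onto $G_p$, so $\mathrm{scl}(w)$ is unchanged. ∎

**Corollary 6.3:** *For every $m$ there is a homomorphism $f:G_p\to\mathbb F_2$ such that $\mathrm{cl}(f(w)^n)=\mathrm{cl}(w^n)$ for $1\le n\le m$. However, every homomorphism from $G_p$ to a free group strictly decreases $\mathrm{scl}(w)$.*

*Proof.* A first order sentence expresses that some tuple satisfies the relator of $G_p$ and gives the words $w,\dots,w^m$ the prescribed commutator lengths. This sentence holds in $G_p$, hence in $\mathbb F_2$. The second assertion follows from Theorems 1.1 and 1.2. ∎

Our last application concerns the Gromov norm of a class $\alpha\in H_2(G;\mathbb Z)$. It is given by $\|\alpha\|=\inf -2\chi^-(\Sigma)/n$, where $\Sigma$ ranges over closed surfaces representing $n\alpha$ with $n\ge1$. By [2], this norm is rational for a single hyperbolic floor over a free group. It need not be rational on the second floor.

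**Proposition 6.4:** *There is a finitely generated model $G^+$ of $T_{fg}$ and a class $\alpha\in H_2(G^+;\mathbb Z)$ such that $\|\alpha\|$ is irrational.*

*Proof.* Let $R$ be a surface of genus $m=\mathrm{cl}(w)$ with one boundary component. Glue $\partial R$ to the loop $w^{-1}$ of $X$. Call the result $X^+$, and put $G^+=\pi_1(X^+)$.

An expression of $w^{-1}$ as a product of $m$ commutators gives a retraction $G^+\to G_p$. The image of $\pi_1(R)$ is non abelian because $w\ne1$. So $G^+$ is a hyperbolic floor over $G_p$, and a model of $T_{fg}$.

The space $X^+$ is aspherical, being an iterated graph of aspherical spaces with $\pi_1$-injective edge maps. After $T$ and $U$ are collapsed to graphs, it has just two $2$-cells, coming from $Q$ and $R$. Both are attached along null-homologous loops of the $1$-skeleton. So the degrees over $Q$ and $R$ identify $H_2(G^+;\mathbb Z)$ with $\mathbb Z^2$. Let $\alpha=(p^2,1)$. We claim that
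$$\|\alpha\|=4\,\mathrm{scl}(w)+4m-2.$$

Let $\Sigma$ represent $n\alpha$; we may discard its sphere components. Make it transverse to a curve in $R$ parallel to $\partial R$. Since this curve is $\pi_1$-injective and $X^+$ is aspherical, a homotopy removes the components of its preimage which bound discs. The preimage then cuts $\Sigma$ into admissible surfaces of degree $n$ for $w$ in $X$ and for $\partial R$ in $R$, without disc components. By (1),
$$-\chi(\Sigma)\ge2n\,\mathrm{scl}(w)+n(2m-1).$$

Conversely, consider the surfaces of degree $n=2t_j$ built in Section 5.2. Choose the discs capping the lifts of $\delta_j$ to be branched covers of $D_j$, and map the discs capping the other null paths into the $1$-skeleton. The degree over $Q$ is then $2p^2t_j=np^2$. Capping each of the $n$ boundary components with a copy of $R$ gives a closed surface representing $n\alpha$. As $j\to\infty$, these surfaces give the reverse inequality. ∎

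All the values found here are quadratic irrationals. We do not know whether scl can be transcendental in a limit group.
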